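\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs,array,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fv}{\mathfrak v}
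\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\newcommand{\sR}{\mathsf R}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\tB}{\widetilde B}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{R\!\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Gromov--Witten cycles of the universal K3 surface]
{Gromov--Witten cycles of the universal K3 surface and the strict
tautological ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

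\begin{abstract}
We prove a conjecture of Pandharipande and Yin. In every genus, and for every
polarizing lattice and curve class, the reduced virtual class of the space of
stable maps to the universal K3 surface pushes forward under evaluation to a
strict tautological class. The statement holds modulo rational equivalence on
the whole moduli stack of quasi-polarized surfaces. It includes imprimitive
classes and allows the insertion of one Hodge class. The main step lifts
Pardon's Gromov--Witten/stable pairs correspondence from homology to Chow
groups for the universal family of threefolds $\mathrm{K3}\times\C$. We show
that both virtual classes specialize canonically to cycles on a single closed
substack of the expected dimension, where homology determines the
multiplicities.
\end{abstract}

\maketitle
\tableofcontents

%=====================================================================
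\section{Introduction and statement of results}\label{sec:intro}

The moduli space of polarized K3 surfaces carries two natural supplies of
algebraic cycles: the Noether--Lefschetz loci, and the $\kappa$ classes
obtained by integrating characteristic classes over the fibers of the universal
surface. Marian, Oprea and Pandharipande~\cite{MOP} assembled them into a
tautological ring and conjectured that the loci alone generate it.
Pandharipande and Yin~\cite{PY} proved this by transporting relations from the
moduli of curves along the reduced Gromov--Witten theory of the universal
surface. Their argument needed certain Gromov--Witten cycles of genus zero and
one to be tautological. They conjectured that the same is true in every genus,
and that conjecture is the subject of this paper.

Let $B$ be a component of the moduli stack of $\Lambda$-polarized K3 surfaces,
let $\pi:\cX\to B$ be the universal surface, and let $\cX^n$ be its $n$th fiber
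power. Write $\sR^*(B)$ and $\sR^*(\cX^n)$ for the strict tautological subrings
of the rational Chow rings; they are recalled in Section~\ref{sec:scope}. For a
nonzero class $L\in\Lambda$, the space of stable maps to the fibers of $\pi$
has a reduced virtual class and an evaluation map
\[
 \epsilon:\Mbar_{g,n}(\pi,L)\longrightarrow\cX^n .
\]
Conjecture~1 of~\cite{PY} asserts that, for admissible $L$,
\begin{equation}\label{eq:conj}
 \epsilon_*[\Mbar_{g,n}(\pi,L)]^{\red}\in\sR^*(\cX^n).
\end{equation}

To state our main result, let $\ell\in A^1(\cX)$ be the class with fiberwise
value $L$ and $\pi_*(\ell\,c_2(T_\pi))=0$. Let $\ell_{(i)}$ be its pullback
from the $i$th factor, $e_k$ the $k$th elementary symmetric polynomial, and
$\EE$ the Hodge bundle of the domain curves.

\begin{theoremA}[Theorem~\ref{thm:main}]
For every $\Lambda$, every nonzero $L\in\Lambda$, and all $g,n,j\geq0$,
\[
 \epsilon_*\bigl(c_j(\EE)\cap[\Mbar_{g,n}(\pi,L)]^{\red}\bigr)
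 =\sum_{a=0}^ne_{n-a}(\ell_{(1)},\ldots,\ell_{(n)})\,\sG(L;g,j,a),
\]
where the coefficients are independent of $n$ and satisfy
\[
 \sG(L;g,j,a)\in\sR^{a+j-g}(B).
\]
In particular~\eqref{eq:conj} holds.
\end{theoremA}

By \cite[Theorem~1]{PY} and its version for $\Lambda$-polarizations, the
coefficients therefore lie in the ring generated by Noether--Lefschetz loci.
The displayed identity is elementary, and it already settles Conjecture~2
of~\cite{PY}, which concerns a single surface (Corollary~\ref{cor:fixed}). The
content of Theorem~A is that the coefficients are tautological.

We prove this by comparison with stable pairs. Let $\Div_L\to B$ be the space
of effective divisors of class $L$ in the fibers of $\pi$. Scale the second
factor of $\cX\times\C$ with equivariant parameter $t$. The reduced theories of
disconnected stable maps and of stable pairs, with holomorphic Euler
characteristic $\chi$, define classes
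\[
 \GW_\chi,\ \PT_\chi\in A_*(\Div_L)[t,t^{-1}]
\]
(see eq.~\eqref{eq:residue}).

\begin{theoremB}[Theorem~\ref{thm:corr}]
The classes $\PT_\chi$ span a finite-dimensional rational vector space. Their
generating series is a rational function of $q$ with values in this space, and
\[
 \sum_\chi\PT_\chi\,q^\chi=\sum_\chi\GW_\chi\,u^{-2\chi}
 \qquad\text{for }-q=e^{iu}.
\]
\end{theoremB}

\medskip
The argument has four parts.
\begin{enumerate}
\item
\emph{Specialization.} A neighborhood of a curve in a threefold has many
deformations, but they exist only locally on the moduli space. We show that the
specialization of the virtual class along these deformations does not depend on
the choices. Neither does the rational equivalence that compares it with the
original class. Both therefore glue (Proposition~\ref{prop:glue}).
\item
\emph{Dimension.} All the specialized classes, for maps and for pairs, push
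forward to one closed substack whose dimension is at most the virtual
dimension. They are thus cycles, and their multiplicities can be computed
analytically. Pardon's theorem compares these multiplicities and yields
Theorem~B.
\item
\emph{Localization.} The torus-fixed stable pairs form virtual projective
bundles over Hilbert schemes of points. This expresses $\PT_\chi$ through
tautological classes and the virtual classes of linear systems
(Proposition~\ref{prop:PT}).
\item
\emph{Elimination.} Two applications of Lemma~\ref{lem:elim} finish the proof.
The first handles linear systems contracted by the quasi-polarization. The
second separates connected maps from disconnected ones.
\end{enumerate}

The correspondence between maps and sheaves was conjectured in~\cite{MNOP}. Its
use for reduced invariants of K3 surfaces goes back to Maulik, Pandharipande
and Thomas~\cite{MPT,PTKKV}. Pardon~\cite{Pardon} proved the primary
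correspondence for families of threefolds with nef anticanonical bundle, in
homology. His theorem is the main external input here, and the regluing
construction and dimension count of Section~\ref{sec:corr} are taken from his
work. The question of a lift to Chow groups was raised by Oberdieck
\cite[Section~5.8]{Oberdieck}.

The closest earlier work is that of Oberdieck and Pandharipande~\cite{OP}. They
combine Pardon's theorem with the geometry of stable pairs to prove a multiple
cover formula for the numbers $\sG(L;g,g-a,a)$, which are the codimension-zero
coefficients in Theorem~A. They also discuss consequences of the conjectural
families correspondence over the moduli space of K3 surfaces. For one surface
and a primitive class, Buelles~\cite{Buelles} proved that the reduced theory
respects tautological rings in cohomology. Statements in cohomology do not
imply~\eqref{eq:conj}, because a homologically trivial cycle on $B$ is not
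known to be rationally trivial. Section~\ref{sec:special} supplies the passage
to rational equivalence. It relies on the canonical rational equivalence of
Vistoli and Kresch~\cite{Vistoli,Kresch1}. Section~\ref{sec:pairs} adapts
methods of Gholampour--Thomas~\cite{GT} and
Ellingsrud--G\"ottsche--Lehn~\cite{EGL}.

We do not prove the extension of~\eqref{eq:conj} to descendants, which is
proposed in~\cite{PY} as a further problem. We also give no closed formula for
the coefficients $\sG(L;g,j,a)$.

\medskip
Sections~\ref{sec:notation} and~\ref{sec:scope} contain notation and
conventions. Section~\ref{sec:divisors} introduces the coefficients and proves
the evaluation identity. Sections~\ref{sec:local}--\ref{sec:corr} prove
Theorem~B. Section~\ref{sec:pairs} analyzes stable pairs, and
Section~\ref{sec:assembly} deduces Theorem~A. Section~\ref{sec:checks} records
two checks. Appendix~\ref{app:EGL} gives the recursion for relative Hilbert
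schemes.

%=====================================================================
\section{Index of notation}\label{sec:notation}

\begin{center}\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}p{0.2\linewidth}p{0.57\linewidth}p{0.14\linewidth}@{}}
\toprule
Symbol & Meaning & Defined\\
\midrule
\multicolumn{3}{@{}l}{\textbf{K3 surfaces}}\\
$B$, $H$, $\lambda$ & Moduli stack, quasi-polarization, Hodge class
 & \S\ref{sec:scope}\\
$\iota:\tB\to B$ & Noether--Lefschetz map & \S\ref{sec:scope}\\
$\ell_\beta$ & Normalized divisor class of $\beta\in\Lambda$ & \eqref{eq:ell}\\
$\Div_\beta$, $\cD$, $h$ & Linear system, universal divisor, hyperplane class
 & \S\ref{sec:divisors}\\
$\sG$, $\sS$ & Push-forwards from stable maps and linear systems
 & \eqref{eq:GS}\\
$B^+$ & Formal thickening of $B$ that obstructs $L$ & \S\ref{sec:divisors}\\
\multicolumn{3}{@{}l}{\textbf{The threefold}}\\
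$Y$, $M$ & $\cX^+\times\C$ and a moduli space of maps or pairs
 & \S\ref{sec:local}\\
$\varpi:M\to P$ & Proper map to a vector bundle over $\Div_L$
 & Lemma~\ref{lem:proper}\\
$\cH$, $\fV$ & Sheaf and stack of first-order deformations & \eqref{eq:H}\\
$\Sigma_M$ & Support of the specialized virtual class
 & Prop.~\ref{prop:glue}\\
\bottomrule
\end{tabular}
\end{center}

%=====================================================================
\section{Scope and conventions}\label{sec:scope}

The ground field is $\C$ and all Chow groups have rational coefficients. Stacks
are of finite type and need not be separated. We use Kresch's Chow
groups~\cite{Kresch2}, with push-forward along proper morphisms of
Deligne--Mumford type as in~\cite{BSS}. Virtual classes are those
of~\cite{BF,Kresch2}. Virtual pullbacks and Grothendieck--Riemann--Roch are
used as in~\cite{Khan}. The virtual localization formula~\cite{GP} is used in
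the form of~\cite{AKLPR}, which needs no global resolution. A class is
\emph{supported} on a closed subset if it is pushed forward from that subset.

An identity between operations built from Chern classes and virtual pullbacks
can be tested over affine schemes. Indeed, an integral stack of
Deligne--Mumford type has a finite cover by a scheme. After blowing up the
complements of the members of an affine cover, this scheme has an ample family
of line bundles. It then carries an affine bundle with affine total
space~\cite{Weibel}.

\step{Moduli of K3 surfaces.}
Let $\Lambda$ be a primitive sublattice of the K3 lattice, of signature
$(1,*)$, and fix $H\in\Lambda$ with $H^2>0$. We denote by $B$ a connected
component of the stack of $\Lambda$-polarized K3 surfaces on which $H$ is nef.
It is a smooth Deligne--Mumford stack. The morphism $\pi$ is smooth and proper.
Since $H$ may fail to be ample, $\pi$ need not be projective and $B$ need not
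be separated. A \emph{Noether--Lefschetz map} $\iota:\tB\to B$ is the finite
map from a stack of the same kind for a lattice
$\widetilde\Lambda\supset\Lambda$, with the same $H$. The identity is allowed,
and each connected component counts as a Noether--Lefschetz locus. Put
$\lambda=c_1(\pi_*\omega_\pi)$ and $c_2=c_2(T_\pi)$.

\step{Tautological classes.}
We follow \cite[Section~0]{PY}. A nonzero $\beta\in\Lambda$ is
\emph{admissible} if its primitive part has square at least $-2$ and
$H\cdot\beta\geq0$, with $\beta$ effective in the case $H\cdot\beta=0$. The
reduced genus-zero invariant $N_0(\beta)$ is then nonzero, and one sets
\[
 \cL_\beta=N_0(\beta)^{-1}\epsilon_*[\Mbar_{0,1}(\pi,\beta)]^{\red}\in A^1(\cX).
\]
The ring $\sR^*(B)$ is generated by the push-forwards, along all
Noether--Lefschetz maps, of products of the classes
$\pi_*(\cL_{\beta_1}\cdots\cL_{\beta_k}c_2^b)$. The ring $\sR^*(\cX^n)$
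contains the pullbacks of $\sR^*(B)$ and of the classes $\cL_\beta$. We need
nothing else about it.

The class $\lambda$ lies in $\sR^1(B)$, by~\cite{BKPS}; see
\cite[Section~0.2]{PY}. The excess bundle for an intersection of
Noether--Lefschetz loci is a sum of copies of the dual Hodge line. Hence
$\sR^*(\tB)$ is additively spanned by push-forwards of products of $\kappa$
classes and powers of $\lambda$, and $\iota_*\sR^*(\tB)\subset\sR^*(B)$.

For any $\beta\in\Lambda$, let $\ell_\beta\in A^1(\cX)$ be the class with
fiberwise value $\beta$ and $\pi_*(\ell_\beta c_2)=0$. It is linear in $\beta$.
For admissible $\beta$,
\begin{equation}\label{eq:ell}
 \ell_\beta=\cL_\beta-\tfrac1{24}\pi^*\pi_*(\cL_\beta c_2).
\end{equation}
Every $\beta$ is a difference of admissible classes, so $\ell_\beta$ and all
$\pi_*(\ell_{\beta_1}\cdots\ell_{\beta_k}c_2^b)$ are tautological. The classes
of $\Lambda$ become line bundles $\cO(\beta)$ on a finite gerbe over $B$, which
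has the same Chow groups. All formulas below are invariant under twisting by
line bundles from the base. We therefore compute as if
$c_1(\cO(\beta))=\ell_\beta$.

%=====================================================================
\section{Linear systems and reduced classes}\label{sec:divisors}

For a perfect complex $K$ of amplitude $[0,1]$, write $\PP(K)$ for the derived
projective bundle of lines in $H^0(K)$. It is quasi-smooth over the base. The
push-forward of $c_1(\cO(1))^a$ against its virtual class is
\begin{equation}\label{eq:segre}
 c_{a+1-\operatorname{rk}K}(-K).
\end{equation}
To see this, test over an affine scheme. There $K=[K^0\to K^1]$, and $\PP(K)$
is the zero locus of a section of $K^1(1)$ on $\PP(K^0)$.

Let $\beta\in\Lambda$ be nonzero. The space $\Div_\beta$ of effective divisors
of class $\beta$ is proper over $B$. Its universal divisor $\cD$ has class
$\ell_\beta+h$ for a class $h\in A^1(\Div_\beta)$. The image of $\Div_\beta$
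lies in the open set where $-\beta$ is not effective. On that set
$R\pi_*\cO(\beta)$ has amplitude $[0,1]$ and
$\Div_\beta=\PP(R\pi_*\cO(\beta))$. This defines $[\Div_\beta]^{\red}$. A
stable map $f$ has an image divisor, defined in families by the determinant of
$Rf_*\cO_C$. We denote the resulting morphism to $\Div_\beta$ by $\dv$, and
every projection to $B$ by $p$. Put
\begin{equation}\label{eq:GS}
\begin{aligned}
 \sG(\beta;g,j,a)&=p_*\bigl(h^ac_j(\EE)\cap[\Mbar_g(\pi,\beta)]^{\red}\bigr),\\
 \sS(\beta;a)&=p_*\bigl(h^a\cap[\Div_\beta]^{\red}\bigr).
\end{aligned}
\end{equation}
These vanish if $H\cdot\beta<0$. We call $\beta$ \emph{exceptional} if
$\beta\ne0$ and $H\cdot\beta=0$.

\begin{proposition}[Evaluation identity]\label{prop:eval}
With $\ell=\ell_L$, one has
\[
 \epsilon_*\bigl(c_j(\EE)\cap[\Mbar_{g,n}(\pi,L)]^{\red}\bigr)
 =\sum_{a=0}^ne_{n-a}(\ell_{(1)},\ldots,\ell_{(n)})\,\sG(L;g,j,a).
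\]
\end{proposition}
\begin{proof}
The $n$-pointed reduced class is the flat pullback of the unpointed one, and
$\EE$ is also a pullback. Let $W\subset\Mbar_g(\pi,L)$ be integral and let
$W_n\subset\Mbar_{g,n}(\pi,L)$ be its preimage. On $W\times_B\cX^n$, compare the
push-forward of $[W_n]$ with the fundamental cycle of the $n$th fiber power of
$\cD$ over $W$. Both $W_n$ and this fiber power are flat over $W$, so the two
cycles are determined by their generic fibers. There both equal
$(f_*[C])^{\times n}$. Their class is $\prod_i(\ell_{(i)}+h)$. Expand the
product and push forward to $\cX^n$.
\end{proof}

\begin{corollary}[A single surface]\label{cor:fixed}
Let $X$ be a projective K3 surface and $L$ an effective class. Then
\[
 \epsilon_*[\Mbar_{g,n}(X,L)]^{\red}
 =N_g(L)\,e_{n-g}(L_{(1)},\ldots,L_{(n)})\in A^{n-g}(X^n),
\]
where $N_g(L)$ is the reduced invariant with $g$ point conditions. This class
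lies in the Beauville--Voisin ring, as predicted by \cite[Conjecture~2]{PY}.
\end{corollary}
\begin{proof}
Apply the preceding proof over a point. Only $a=g$ contributes, and the case
$n=g$ identifies the coefficient.
\end{proof}

\begin{lemma}[The two direct cases]\label{lem:direct}
If $H\cdot\beta>0$, every $\sS(\beta;a)$ is tautological. If $\beta$ is
exceptional, every $\sG(\beta;g,j,a)$ is tautological.
\end{lemma}
\begin{proof}
In the first case $-\beta$ is nowhere effective. The claim follows
from~\eqref{eq:segre} and Grothendieck--Riemann--Roch.

In the second case the Hodge index theorem shows that $|\beta|$ has at most one
member on each fiber, so $\Div_\beta\to B$ is injective. The class
$\dv_*(c_j(\EE)\cap[\Mbar_g(\pi,\beta)]^{\red})$ has dimension $\dim B+g-j$. It
vanishes unless $j=g$ and $(\Div_\beta)_{\red}=B$, and it is then a multiple of
$[B]$. It remains to show that $h$ is tautological in this situation. A very
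general fiber has Picard lattice $\Lambda$. Hence $\cD=\sum m_i\cD_i$, where
$\cD_i$ is the universal divisor of an exceptional root $\delta_i\in\Lambda$
that is effective on every fiber. Such a root is admissible. The proof of
Proposition~\ref{prop:eval} gives $\cL_{\delta_i}=[\cD_i]$. Thus
$h=\sum m_i(\cL_{\delta_i}-\ell_{\delta_i})$, which is tautological
by~\eqref{eq:ell}.
\end{proof}

\step{Reduced classes as ordinary virtual classes.}
Fix $L\neq0$. Choose a primitive sublattice $\Lambda'\subset\Lambda$ of corank
one that does not contain $L$. Let $B^+$ be the formal stack of infinitesimal
deformations of the surfaces of $B$ on which $\Lambda'$ remains algebraic, and
let $\cX^+\to B^+$ be its universal surface. The stack $B^+$ is smooth, and $B$
is the smooth divisor on which $L$ extends.

The derived relative Picard space of $\cX^+$ is quasi-smooth over $B^+$, with
obstruction line $R^2\pi_*\cO$. The determinant map from stable maps to this
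space is quasi-smooth, and its relative obstruction theory is the reduced
one~\cite{STV}; see also~\cite{MP}. The next lemma, with $k=1$ and
$\beta_1=L$, shows that the ordinary virtual class over $B^+$ is the reduced
class over $B$.

\begin{lemma}\label{lem:pic}
Consider a component of the $k$-fold derived fiber power of the Picard space
over $B^+$, with universal classes $\beta_1,\ldots,\beta_k$ whose span contains
$L$. Its classical truncation is a Noether--Lefschetz locus $\tB$ of $B$. Its
virtual class is $(-\lambda)^e\cap[\tB]$, where
$e=k-1-\operatorname{codim}(\tB,B)$.
\end{lemma}
\begin{proof}
Let $\widetilde\Lambda$ be the saturation of the span of $\Lambda'$ and the
$\beta_i$. It contains $\Lambda$. By local Torelli, the truncation is the smooth
locus on which $\widetilde\Lambda$ remains algebraic. Its obstruction bundle is
the cokernel of $T_{B^+}\to(R^2\pi_*\cO)^{\oplus k}$. This is the tensor product
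of $R^2\pi_*\cO$ with the dual of the constant space of linear relations among
the $\beta_i$ modulo $\Lambda'$. That space has dimension $e$.
\end{proof}

%=====================================================================
\section{The local K3 threefold}\label{sec:local}

Let $Y=\cX^+\times\C$, with coordinate $z$ on the second factor, and let $T_Y$
be its tangent bundle relative to $B^+$. The torus $\C^*$ scales the second
factor. Let $M^{\GW}_\chi$ be the space of stable maps of class $L$ to the
fibers of $Y$, with $\chi(\cO_C)=\chi$. The domain may be disconnected, but no
connected component is contracted. Let $M^{\PT}_\chi$ be the space of stable
pairs $\cO\to F$ of class $L$ with $\chi(F)=\chi$. The letter $M$ stands for any
one of these spaces, and $G$ for the universal sheaf $f_*\cO_C$ or $F$.

Taking determinants on $\cX^+$ extends $L$ to a line bundle with a section.
Hence $M$ is an algebraic stack over $B$, with a morphism $\dv:M\to\Div_L$. We
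give $M$ its usual obstruction theory relative to $B^+$. The virtual dimension
is $\nu=\dim B^+$. The fixed locus is proper over $B$, and we define $\GW_\chi$
and $\PT_\chi$ by
\begin{equation}\label{eq:residue}
 \dv_*\frac{[M^{\C^*}]^{\vir}}{e(N^{\vir})}\in A_*(\Div_L)[t,t^{-1}].
\end{equation}

Fix $d$ such that each divisor in $\Div_L$ has at most $d$ irreducible
components, counted with multiplicity. Let $P\to\Div_L$ be the pullback of the
sum of $d$ copies of the de Rham bundle $H^2_{\mathrm{dR}}(\cX/B)$, with weights
$1,\ldots,d$. A compact $1$-cycle in a fiber of $Y$ has the form
$\sum m_i\,C_i\times\{z_i\}$. We send it to the point
\[
 \Bigl(\sum m_iC_i,\ \Bigl(\sum m_iz_i^{\,j}[C_i]\Bigr)_{1\le j\le d}\Bigr)\in P .
\]

\begin{lemma}\label{lem:proper}
The resulting map $\varpi:M\to P$ is proper and equivariant. It is a morphism
after a finite homeomorphism of the source, and so it induces a push-forward on
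Chow groups. The class $\varpi_*[M]^{\vir}$ is the image of~\eqref{eq:residue}
under the zero section.
\end{lemma}
\begin{proof}
The coordinates of $\varpi$ are integrals over the cycle of $z^j$ times a closed
two-form, so $\varpi$ is continuous. On finite covers of the strata of a
suitable stratification, the $z_i$ and $[C_i]$ are algebraic. Thus the graph of
$\varpi$ is closed and constructible, and it maps to $M$ by a finite
homeomorphism.

The corresponding moduli space for $\cX\times\PP^1$ is proper over $B$. For
properness it is therefore enough to bound the $z_i$ over a compact subset of
$P$. Locally on $B$, choose a smooth family of K\"ahler forms. Pairing with them
bounds the sums $\sum w_iz_i^{\,j}$ for $1\le j\le d$. Here the weights
$w_i=m_i\operatorname{vol}(C_i)$ stay in a compact interval of positive numbers.
If the $z_i$ were unbounded, we could divide by $\max|z_i|$ and pass to a limit.
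This would give positive weights on at most $d$ points, not all zero, with
vanishing power sums for $1\le j\le d$. The Vandermonde determinant excludes
this. The last assertion is the virtual localization formula.
\end{proof}

Push-forward along the zero section of $P$ is injective once $t$ is inverted.
So it suffices to prove Theorem~B for the classes
$\varpi_*[M]^{\vir}\in A^{\C^*}_\nu(P)$. This group is an ordinary Chow group of
a finite-dimensional Borel construction. Accordingly, \emph{until the end of
Section~\ref{sec:corr}} we replace $B$ and $B^+$ by their products with a fixed
large projective space. We replace the factor $\C$ by the total space of
$\cO(1)$, and increase $\nu$ to the new value of $\dim B^+$. The torus plays no
further role. The function $z$ is now a local fiber coordinate, and the
resulting twists by powers of $\cO(1)$ are suppressed.

The bundle $T_Y$ is pulled back from $\cX^+$. The thickened divisor $d\cD$ is
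flat over $\Div_L$. Hence the following complex on $\Div_L$ is perfect of
amplitude $[0,1]$:
\begin{equation}\label{eq:H}
 \mathcal K=\bigoplus_{j=0}^{d-1}R\pi_*(T_Y|_{d\cD})\,z^j,\qquad
 \cH=h^1(\mathcal K),\qquad \fV=h^1/h^0(\mathcal K).
\end{equation}
Here $\fV$ is a vector bundle stack over $\Div_L$. Denote its relative dimension
by $\rho$, and its pullbacks to $M$ and $P$ by $\fV_M$ and $\fV_P$. The sheaf
$\cH$ controls first-order deformations of $Y$ near the curves of every $M$ at
once, as the next lemma shows.

\begin{lemma}\label{lem:H}
Let $\Gamma\subset Y\times_{B^+}M$ be defined by the zeroth Fitting ideal of
$G$. Restriction gives a surjection from $\cH|_M$ onto the first direct image of
$T_Y|_\Gamma$. The fiber of this direct image at $x\in M$ is
$H^1(\Gamma_x,T_Y)$, where $\Gamma_x$ is the Fitting support of $G_x$.
\end{lemma}
\begin{proof}
For a proper family of curves, $R^1$ commutes with base change. It is unchanged
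if the family is modified along a subset that is finite over the base. We may
therefore ignore the images of contracted components of a stable map. Away from
them $G$ is flat over $M$ and commutes with base change. This proves the last
assertion.

Near a generic point of a fiber of $\cD$, the push-forward of $G$ to $\cX$ has a
square presentation whose determinant is the equation of $\cD$. So this equation
annihilates $G$. At the generic points of the fibers of $\Gamma$, the sheaf $G$
has at most $d$ generators. Its Fitting ideal there contains the $d$th power of
its annihilator. Hence $\Gamma\subset d\cD\times\C$ outside a subset finite over
$M$, and the restriction map is defined.

Surjectivity can be checked at a point $x$ with divisor $D$. Over the generic
point of a component of $D$, let $G_x$ have lengths $l_i$ at the heights $z_i$.
Then $\sum l_i\leq d$, and $\prod(z-z_i)^{l_i}$ vanishes on $\Gamma_x$ there.
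Thus $1,z,\ldots,z^{d-1}$ generically span $\cO_{\Gamma_x}$ over $\cO_{dD}$.
Surjectivity on $H^1$ follows.
\end{proof}

%=====================================================================
\section{Canonical specialization of the virtual class}\label{sec:special}

\subsection{Local deformations}

\begin{definition}\label{def:chart}
Let $D\in\Div_L$ lie over $b\in B$, and pass to an affine \'etale neighborhood
of $b$. A \emph{chart} at $D$ consists of:
\begin{enumerate}[label=(\roman*)]
\item an open set $U\subset\cX$ containing $D$, with thickening
$U^+\subset\cX^+$;
\item a finite-dimensional vector space $V$, with coordinates $v=(v_i)$, and a
linear map $V\to\bigoplus_{j<d}H^1(U,T_Y)z^j$ such that the induced map
$\kappa:V\otimes\cO\to\cH$ is surjective near $D$;
\item a deformation $Y_V$ of $U^+\times\C$ over $B^+\times\Spf\C[[v]]$ whose
Kodaira--Spencer map along $B\times\{0\}$ is the given one.
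\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:charts}
There is a chart at every point of $\Div_L$.
\end{lemma}
\begin{proof}
A multiple of $H$ defines a contraction $c:\cX\to\overline\cX$ to a projective
family over the affine base. It is an isomorphism outside a closed subset
$\Theta\subset\overline\cX$ that is finite over the base. Choose two ample
hypersurfaces with no common point on $c(D)\cup\Theta_b$. After shrinking the
base, they have no common point on $\Theta$. The complement $\overline U$ of
their intersection is a union of two affines. Put $U=c^{-1}(\overline U)$.

For a coherent sheaf on $U$, the first direct image under $c$ is supported on the
affine scheme $\Theta$, and the higher ones vanish. The Leray spectral sequence
shows that $H^2$ of every coherent sheaf on $U$ vanishes. Hence
$H^1(U,T_Y)\to H^1(dD,T_Y)$ is surjective, which gives (ii). Deformations of
$U^+\times\C$ are unobstructed for the same reason, which gives (iii).
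\end{proof}

In a chart, let $M_V$ be the formal moduli space of maps or pairs with proper
support in $Y_V$. Its locus $v=0$ is an open substack of $M$, and its
obstruction theory restricts to that of $M$. Let $\fE\to M$ be the obstruction
vector bundle stack and $\mathfrak c\subset\fE$ the intrinsic normal cone, so
that $[M]^{\vir}=0^!_{\fE}[\mathfrak c]$.

\subsection{The two-parameter degeneration}

\'Etale locally, $M_V$ is defined by an ideal $I$ in a regular excellent domain
$R=\cO_A[[s,v]]$. Here $A$ is smooth and affine over $B$, and $s$ is an equation
of $B$ in $B^+$. The obstruction theory is presented by a trivial bundle $E$ and
generators $\sigma=(\sigma_i)$ of $I$. Put $\fv=(v)$ and
\[
 W=\Spec R[\tau_1,\tau_2,I/\tau_1,\fv/\tau_2].
\]
The functions $\sigma/\tau_1$ and $v/\tau_2$ embed the locus $\tau_1=\tau_2=0$ in
$E|_M\times V$. This locus is of finite type over $\C$.

We can specialize $[W]$ to it in two orders. Setting $\tau_2=0$ first gives the
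product of $V$ with the normal cone of $M$. Setting $\tau_1=0$ first gives the
normal cone of $M_V$, and $\tau_2=0$ then specializes this cone along $v=0$. Call
the resulting cycle $\mathfrak c_V$. It lies over the normal cone
$\Sigma_V\subset M\times V$ of $M$ in $M_V$.

The two cycles are related by a canonical rational equivalence
$\varrho_V$~\cite{Vistoli,Kresch1}. On each prime divisor of the normalization
of $W$ where both $\tau_1$ and $\tau_2$ vanish, take the tame symbol of
$\tau_1$ and $\tau_2$. Then take its norm to the image in $W$. The sum of the
divisors of these functions is the difference of the two cycles. The triple
\[
 \mathfrak d_V=(\Sigma_V,\mathfrak c_V,\varrho_V)
\]
is compatible with pullback along regular morphisms, in particular along smooth
morphisms and completions.

Any two presentations are dominated by the product embedding. The spaces $W$
are then related by smooth maps that preserve $\tau_1,\tau_2$ and commute with
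the maps to $\fE\times V$. Cycles and rational equivalences satisfy smooth
descent \cite[Section~2.1]{Kresch2}. So $\mathfrak c_V$ and $\varrho_V$ are
defined on $\fE\times V$, just as the intrinsic normal cone is defined on $\fE$.

\subsection{Independence of the deformation}

Fix a closed point $x\in M$ over $b$. The completion of $\mathfrak d_V$ at $x$
depends only on the induced deformation, over $\widehat\cO_{B^+,b}[[v]]$, of the
formal completion of $Y$ along the curve of $x$. In the next lemma we allow any
deformation of this formal completion.

Let $O$ be the completed local ring of $M_V$ at $x$, computed on an \'etale
cover, and let $O_k=O/\mathfrak m^k$. Let $\Gamma_k$ be the Fitting support of
the universal object over $O_k$, and put
\[
 \mathscr H=\varprojlim_kH^1(\Gamma_k,T_{Y_V}).
\]
As in Lemma~\ref{lem:H}, these groups commute with base change. Hence
$\mathscr H$ is a finite $O$-module with
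$\mathscr H/\mathfrak m\mathscr H=H^1(\Gamma_x,T_Y)$. Kodaira--Spencer classes
give a map $\mathrm{ks}:V\otimes O\to\mathscr H$.

\begin{lemma}[Adding a parameter]\label{lem:add}
Let $V=V_1\oplus\C$, with coordinates $(v_i,w)$, and suppose that $V_1$ surjects
onto $H^1(\Gamma_x,T_Y)$. Let $r_i\in O/\fv=\widehat\cO_{M,x}$ satisfy
\[
 \mathrm{ks}(\partial_w)=\sum_ir_i\,\mathrm{ks}(\partial_{v_i})
 \quad\text{in }\mathscr H/\fv\mathscr H .
\]
Then, over $\widehat\cO_{M,x}$, the triple $\mathfrak d_V$ is the pullback of
$\mathfrak d_{V_1}$ under $(v_i,w)\mapsto(v_i+r_iw)$.
\end{lemma}
\begin{proof}
We construct a vector field on $M_V$ and then straighten it.

\step{1. The vector field.}
By Nakayama's lemma $V_1\otimes O\to\mathscr H$ is surjective. Lift the $r_i$ to
$O$ and correct the lifts by elements of $\fv$, so that the displayed relation
holds in $\mathscr H$. The derivation
\[
 \delta=\partial_w-\sum_ir_i\partial_{v_i}
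\]
from the ring of the base to $O$ defines a first-order deformation
$Y_\varepsilon$ of the threefold over $O_k$. Its class vanishes in
$H^1(\Gamma_k,T_{Y_V})$. This class is the obstruction to extending the inclusion
of $\Gamma_k$ to a morphism
\[
 \Gamma_k\times\Spec\C[\varepsilon]/(\varepsilon^2)\longrightarrow Y_\varepsilon
\]
over $O_k[\varepsilon]/(\varepsilon^2)$. So such a morphism exists.

The universal stable map factors through $\Gamma_k$, and the universal stable
pair is a pair on $\Gamma_k$. Extend the object trivially over $\varepsilon$, and
compose with this morphism or push forward along it. The result is a family in
$Y_\varepsilon$. Thus $\delta$ extends to a derivation $O\to O_k$. The extensions
form a nonempty finite-dimensional affine space for each $k$, so their inverse
limit is nonempty. We obtain a derivation of $O$. Write $O=\widehat R/I$, and
lift it to a derivation $\xi$ of $\widehat R$ with
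\[
 \xi(w)=1,\qquad \xi(v_i)=-r_i,\qquad \xi(I)\subset I,
\]
where the $r_i$ now denote lifts to $\widehat R$.

\step{2. Straightening.}
The formula
\[
 \Psi(f)=\sum_{j\geq0}\frac{(-w)^j}{j!}\,\xi^j(f)
\]
defines a ring homomorphism that kills $w$ and is the identity modulo $w$. With
$R_1=\widehat R/(w)$, it gives an isomorphism $R_1[[w]]\cong\widehat R$. Since
$\xi(\sigma)=c\,\sigma$ for some matrix $c$,
\[
 \Psi(\sigma)=g\,\sigma\quad\text{with }g\equiv1\bmod w,\qquad
 \Psi(v_i)\equiv v_i+r_iw\bmod w^2 .
\]
Hence $I$ is generated by $\Psi(\sigma)$, and $\fv$ by $w$ and the $\Psi(v_i)$.
Rees algebras commute with flat base change. So the space $W$ for $V$ is obtained
from the product of the space for $V_1$ with the affine line of $w/\tau_2$, by
the regular base change $R_1[w]\to R_1[[w]]$. This identification preserves
$\tau_1$ and $\tau_2$.

On $\tau_1=\tau_2=0$ the functions $w$ and $w^2/\tau_2$ vanish. The induced map is
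therefore the identity on $M$ and on $E$, and it sends $(v_i,w)$ to
$(v_i+r_iw)$. Compatibility of the triple with regular morphisms finishes the
proof.
\end{proof}

\begin{proposition}[The global specialized class]\label{prop:glue}
For each $M$ there are a closed substack $\Sigma_M\subset\fV_M$ and a class
$[\Sigma_M]^{\vir}\in A_{\nu+\rho}(\Sigma_M)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The image of $[\Sigma_M]^{\vir}$ in $A_*(\fV_M)$ is the flat pullback of
$[M]^{\vir}$.
\item Let $Y_V$ be a complex analytic deformation whose Kodaira--Spencer classes
along $B$ are those of a chart. Then $\Sigma_M$ pulls back under
$M\times V\to\fV_M$ to the normal cone of $M$ in the analytic space $M_V$. In
Borel--Moore homology, $[\Sigma_M]^{\vir}$ pulls back to the specialization of
$[M_V]^{\vir}$ to this cone.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:H}, a relation in $\cH$ implies the same relation in
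$\mathscr H/\fv\mathscr H$. Surjectivity of $\kappa$ implies surjectivity onto
$H^1(\Gamma_x,T_Y)$. Iterating Lemma~\ref{lem:add} gives the following statement
at every closed point $x$.
\begin{itemize}
\item[$(*)$] Suppose that $V_1\subset V$ both surject onto $\cH$, and that
$r:V\otimes\cO_M\to V_1\otimes\cO_M$ is a retraction with $\kappa r=\kappa$. Then
$\mathfrak d_V=r^*\mathfrak d_{V_1}$.
\end{itemize}
Equality of triples can be checked after completion at all closed points.

\step{1. Descent to $\fV$.}
Add to $V$ a parameter on which the deformation does not depend. Any local
section $r$ of $\ker(\kappa|_M)$ gives a retraction $(v,w)\mapsto v+rw$.
Comparing it with the retraction for $r=0$ shows that $\mathfrak d_V$ is
invariant under translation by $r$. Since $\kappa$ is surjective,
$M\times V\to\fV_M$ is a smooth cover. Its groupoid is the action of a vector
bundle on $M$, by translations through sections of $\ker(\kappa|_M)$. Hence
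$\mathfrak d_V$ descends: $\Sigma_V$ to $\fV_M$, and $\mathfrak c_V$ and
$\varrho_V$ to $\fE\times_M\fV_M$.

\step{2. Comparison of charts.}
Let $V$ and $V'$ be two charts at $x$. Cover the curve of $x$ by two affine open
sets. A deformation of the formal completion is trivial on each of them, so it is
given by one gluing automorphism. The product of the two gluing automorphisms
defines a deformation with parameter space $V\oplus V'$ that restricts to both.
Choose retractions onto $V$ and onto $V'$ compatible with the maps to $\fV_M$. By
$(*)$, the descended triples for $V$, $V\oplus V'$ and $V'$ agree.

\step{3. The global class.}
We obtain a closed substack $\Sigma_M$, and a cycle $\mathfrak c'$ on
$\fE\times_M\fV_M$ lying over $\Sigma_M$. We also obtain a rational equivalence
between $\mathfrak c'$ and the pullback of $[\mathfrak c]$. Put
$[\Sigma_M]^{\vir}=0^!_{\fE}[\mathfrak c']$. The rational equivalence proves (i).

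An analytic deformation also induces a deformation of the formal completion along
each curve, so Step~2 applies to it. Thus $\mathfrak c'$ pulls back to the
specialization of the analytic intrinsic normal cone of $M_V$. Specialization
commutes with $0^!_{\fE}$, which proves (ii).
\end{proof}

%=====================================================================
\section{The correspondence in Chow groups}\label{sec:corr}

We quote the case of Chern number zero of Pardon's theorem. The analytic moduli
spaces and their virtual classes are taken from his paper along with it. For
fixed $\chi$, both moduli spaces are proper over the Barlet space of compact
$1$-cycles.

\begin{theorem}[Pardon, {\cite[Theorem~1.7]{Pardon}}]\label{thm:pardon}
Let $\mathcal Y\to S$ be a family of complex threefolds, not necessarily compact,
over a complex manifold. Suppose that $c_1(T_{\mathcal Y/S})$ has degree zero on
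every compact curve in a fiber. Let $Z$ be the space of compact $1$-cycles in the
fibers, and let $\gamma\in H^*_c(Z)$. Then
\[
 \sum_\chi\bigl\langle\gamma,[M^{\PT}_\chi]^{\vir}\bigr\rangle q^\chi
\]
is the expansion of a rational function. Under $-q=e^{iu}$ it becomes
$\sum_\chi\langle\gamma,[M^{\GW}_\chi]^{\vir}\rangle u^{-2\chi}$.
\end{theorem}

\begin{theorem}\label{thm:corr}
The classes $\PT_\chi$ span a finite-dimensional vector space, and
$\sum_\chi\PT_\chi q^\chi$ is a rational function with values in it. Under
$-q=e^{iu}$ this function becomes $\sum_\chi\GW_\chi u^{-2\chi}$. In particular
the $\GW_\chi$ and the $\PT_\chi$ have the same span over $\Q$.
\end{theorem}
\begin{proof}
We deform analytically near a fiber of $\varpi$, bound the dimension of the
deformed cycle space, and then compare multiplicities.

\step{1. An analytic deformation.}
Fix $y\in P$, with divisor $D$ over $b\in B$, and take a chart $V$ at $D$. By
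local Torelli, $B^+$ is locally the completion along $B$ of a complex manifold
$S$ that carries a family of K3 surfaces. Cover $D$ by two Stein open subsets
$U_1,U_2$ of this family. Represent a basis of $V$ by vertical vector fields
$\vartheta_i$ on $(U_1\cap U_2)\times\C$, polynomial in $z$. This is possible over
$B$, and the fields extend over $S$ because $U_1\cap U_2$ is Stein.

Choose a disk containing the heights of all cycles over $y$. Reglue the products
of $U_1$ and $U_2$ with this disk by the time-one flow of $\sum v_i\vartheta_i$.
After shrinking we obtain a family of threefolds $Y_V\to S\times V$, with $v$
small. Its fibers have topologically trivial first Chern class.

Let $Z_V$ be its space of cycles, and $Z\subset Z_V$ the locus $v=0$. Let
$Z_y\subset Z$ be the compact set of cycles over $y$. We work near $Z_y$. Put
$k=\nu+\dim V$.

\step{2. The dimension of the cycle space.}
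Choose a subspace $V_0\subset V$ mapping isomorphically onto the fiber $\cH(D)$.
Fix $\chi$ and consider the analytic space $M^{\GW}_{V,\chi}$. The groups
$H^1(\Gamma_x,T_{Y_V})$ are the fibers of a coherent sheaf on it. By
Lemma~\ref{lem:H}, $V_0$ surjects onto them at all points over $Z_y$. By
Nakayama's lemma and properness, it does so at all points over a neighborhood of
$Z_y$.

Every cycle is the image of a stable map. By Baire's theorem, each local
irreducible component of $Z_V$ lies in the image of one $M^{\GW}_{V,\chi}$. So
finitely many $\chi$ cover a neighborhood of $Z_y$. After shrinking, we conclude
that for every cycle of $Z_V$, with normalized support $f:C\to Y_V$, the map
\begin{equation}\label{eq:regular}
 V_0\longrightarrow H^1(C,f^*T_{Y_V})
\end{equation}
is surjective. Here we used that $H^1(\Gamma_x,T_{Y_V})$ surjects onto the target.

Thus the space of maps from smooth curves to the fibers of $Y_V$ is smooth at
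$f$, of the expected dimension $k$. The space $Z_V$ is covered by countably many
holomorphic images of such manifolds. Hence
\begin{equation}\label{eq:dim}
 \dim Z_V\leq k .
\end{equation}

\step{3. A common algebraic support.}
Let $\rho_0$ bound the dimensions of the fibers of $\cH$ on $\Div_L$.
By~\eqref{eq:regular} and Riemann--Roch, a component of $C$ of genus $g$ satisfies
$3g-3\leq\rho_0$. The number of components of a cycle, counted with multiplicity,
can only go up in a limit. So it is at most $d$ near $Z_y$. Take a disjoint union
of copies of the normalized components. This represents every cycle near $Z_y$ by
a stable map with $-d\rho_0\leq\chi\leq d$. The range is independent of $y$.

Let $\Phi\subset\fV_P$ be the union of the images of $\Sigma_M$ for the finitely
many spaces $M=M^{\GW}_\chi$ in this range. It is a closed algebraic substack, by
Lemma~\ref{lem:proper}. A proper surjection maps normal cones along $v=0$ onto
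normal cones. By Proposition~\ref{prop:glue}(ii), the pullback of $\Phi$ to
$P\times V$ is therefore, near $y$, the image of the normal cone of $Z$ in $Z_V$.
This cone has dimension at most $k$, by~\eqref{eq:dim}, and its map to $P\times V$
is holomorphic on the strata of a stratification. It also receives the normal cone
of $M$ in $M_V$ for every $M$. Consequently
\[
 \dim\Phi\leq\nu+\rho,
\]
and $\Phi$ contains the image of $\Sigma_M$ for \emph{every} space $M$ of maps or
pairs.

Let $\Phi_1,\ldots,\Phi_N$ be the components of $\Phi$ of dimension $\nu+\rho$.
They form a basis of $A_{\nu+\rho}(\Phi)$. So there are unique rational numbers
$m_i(M)$ with
\[
 \varpi_*[\Sigma_M]^{\vir}=\sum_{i=1}^Nm_i(M)[\Phi_i].
\]
Proposition~\ref{prop:glue}(i) gives
\begin{equation}\label{eq:finite}
 \varpi_*[M]^{\vir}=\sum_{i=1}^Nm_i(M)\,0^!_{\fV}[\Phi_i]\quad\text{in }A_\nu(P).
\end{equation}

\step{4. The multiplicities.}
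Fix $i$, and choose $y$ in the image of $\Phi_i$. Let $Z_\alpha$ be the
$k$-dimensional irreducible components of $Z_V$; only finitely many meet $Z_y$.
By~\eqref{eq:dim}, the push-forward of $[M_V]^{\vir}$ to $Z_V$ has a unique
expression $\sum_\alpha a_\alpha(M)[Z_\alpha]$ in Borel--Moore homology. The number
$a_\alpha(M)$ is the pairing with the compactly supported class of a general point
of $Z_\alpha$. By Theorem~\ref{thm:pardon}, the series
$\sum_\chi a_\alpha(M^{\PT}_\chi)q^\chi$ is rational and corresponds to
$\sum_\chi a_\alpha(M^{\GW}_\chi)u^{-2\chi}$.

Specialization commutes with proper push-forward. By
Proposition~\ref{prop:glue}(ii), the pullback of $\varpi_*[\Sigma_M]^{\vir}$ to
$P\times V$ is, near $y$, the sum of $a_\alpha(M)$ times the push-forward of the
specialization of $[Z_\alpha]$. This is an equality in the top Borel--Moore
homology of the pullback of $\Phi$. Reading off the coefficient along $\Phi_i$
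gives
\[
 m_i(M)=\sum_\alpha c_\alpha\,a_\alpha(M),
\]
with constants $c_\alpha$ that do not depend on $M$. So the two generating series
of $m_i$ correspond. Equation~\eqref{eq:finite} and Lemma~\ref{lem:proper} now
prove the identity.

Finally, a linear functional kills all $\PT_\chi$ if and only if it kills the
rational function, and this happens if and only if it kills all $\GW_\chi$. Hence
the spans agree.
\end{proof}

%=====================================================================
\section{Stable pairs and Hilbert schemes}\label{sec:pairs}

We return to the original base $B$ and compute~\eqref{eq:residue} for stable
pairs. Consider the following data: classes $D_0,\ldots,D_{r-1}$ on a locus $\tB$
as in Lemma~\ref{lem:pic}, integers $n_i\geq0$, and integers $m_i\geq1$ with
$L=\sum m_iD_i$. Put $D_r=0$ and $n_r=0$, and set
\[
 \beta_i=D_i-D_{i+1},\qquad \mu_i=m_0+\cdots+m_i,\qquad\text{so that }
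 L=\sum_i\mu_i\beta_i .
\]
We require $n_{i+1}>n_i$ whenever $\beta_i=0$. In particular $\beta_{r-1}\neq0$.
Let $\mathbf H$ be the fiber product over $\tB$ of the relative Hilbert schemes
$\Hilb^{n_i}$, with universal ideals $J_i$, and put
\[
 K_i=\RHom_\pi(J_{i+1},J_i(\beta_i)),\qquad J_r=\cO .
\]
By Serre duality, $H^2(K_i)$ is dual to $\Hom(J_i(\beta_i),J_{i+1})$ on each fiber.
It vanishes everywhere if $\beta_i=0$. If $\beta_i\neq0$, it vanishes wherever
$-\beta_i$ is not effective. In both cases $K_i$ has amplitude $[0,1]$ on an open
set containing all points where $H^0(K_i)\neq0$. So $\PP(K_i)$ is defined, and it
is proper over $\mathbf H$.

\begin{proposition}[The fixed loci]\label{prop:fixed}
The fixed locus of $M^{\PT}_\chi$ is the disjoint union of the spaces
\[
 \PP(K_0)\times_{\mathbf H}\cdots\times_{\mathbf H}\PP(K_{r-1}),\qquad
 \chi=\sum_im_i\bigl(n_i-\tfrac12D_i^2\bigr).
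\]
Its virtual class is the virtual pullback of $(-\lambda)^e\cap[\mathbf H]$, with
$e$ as in Lemma~\ref{lem:pic}.
\end{proposition}
\begin{proof}
A fixed pair is graded by powers of $z$. Purity of $F$ excludes negative degrees.
Its graded pieces are stable pairs $I_j=[\cO\to F_j]$ on the surface, with $F_j=0$
for $j\geq k$, say. The derived dual $\cE_j$ of $I_j$ is an ideal sheaf of points
twisted by the support divisor of $F_j$ \cite[Appendix~B]{PTBPS}. Multiplication
by $z$ dualizes to a chain of nonzero maps
\[
 \cO=\cE_k\longrightarrow\cE_{k-1}\longrightarrow\cdots\longrightarrow\cE_0 .
\]
Conversely, every such chain of torsion-free sheaves of rank one arises from a
unique fixed pair.

This construction defines a morphism from the derived moduli space of chains to
the derived fixed locus, and it is bijective on points. For the graded complex
$I=\bigoplus I_j$ on the threefold, the invariant part of $\RHom(I,I)$ is the
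fiber of
\[
 \bigoplus_{j=0}^k\RHom(I_j,I_j)\longrightarrow
 \bigoplus_{j=0}^{k-1}\RHom(I_j,I_{j+1}).
\]
By restriction to $z\neq0$, the trace is the projection to
$\RHom(I_k,I_k)=R\Gamma(\cO)$. The traceless part therefore governs deformations of
the chain with $\cE_k=\cO$ held fixed. So the morphism is an isomorphism on tangent
complexes, and hence an isomorphism.

A nonzero map between two of the $\cE_j$ with the same Chern character is
invertible. Deleting these repetitions does not change the derived moduli space.
There remain $r$ distinct sheaves $J_i(D_i)$, with multiplicities $m_i$.
Torsion-free sheaves of rank one have no traceless obstructions on a K3 surface.
Their derived moduli space, taken modulo scalars, is thus smooth over the derived
Picard space, with the Hilbert schemes as fibers. Nonzero maps between consecutive
sheaves, up to scalars, form the bundles $\PP(K_i)$. Lemma~\ref{lem:pic} gives the
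virtual class. The value of $\chi$ follows from Riemann--Roch.
\end{proof}

The next lemma is the comparison theorem of \cite[Theorem~5]{GT}. We include a
proof that works in our families.

\begin{lemma}\label{lem:compare}
Let $\beta\neq0$, and let $J,J'$ be the universal ideals of subschemes $Q,Q'$ of
lengths $n,n'$. Put $K=\RHom_\pi(J',J(\beta))$ and $K^\circ=R\pi_*\cO(\beta)$.
Virtual pullback to $\PP(K)$, followed by push-forward to $\PP(K^\circ)$, equals
virtual pullback to $\PP(K^\circ)$ followed by cap product with
$c_{n+n'}((K^\circ-K)(1))$.
\end{lemma}
\begin{proof}
Restrict to the open set where $-\beta$ is not effective, and test over an affine
scheme. Put
\[
 K'=\RHom_\pi(J',\cO(\beta)),\qquad K''=\RHom_\pi(J',\cO_Q(\beta)).
\]
There are exact triangles $K\to K'\to K''$ and $K^\circ\to K'\to N[-1]$. Here $N$
is the rank $n'$ bundle with fibers $\Ext^2(\cO_{Q'},\cO(\beta))$, and $K''$ has
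amplitude $[0,1]$ and rank $n$. The second triangle splits, because its extension
class lies in $H^2(N^\vee\otimes K^\circ)=0$.

On each fiber, $H^1(K')\to H^1(K'')$ is surjective since $H^2(K)=0$. It vanishes on
$H^1(K^\circ)$, where it factors through $H^1(\cO_Q(\beta))=0$. Hence $N$ surjects
onto $H^1(K'')$. The cone $\mathcal N$ of $N[-1]\to K''$ is therefore a vector
bundle of rank $n+n'$, and $K$ is the fiber of $K^\circ\to\mathcal N$. Thus
$\PP(K)$ is the derived zero locus of a section of $\mathcal N(1)$ on
$\PP(K^\circ)$.
\end{proof}

\begin{proposition}[Structure of the pairs classes]\label{prop:PT}
Every $t$-coefficient of $p_*(h^a\cap\PT_\chi)$ is a finite sum of classes
\begin{equation}\label{eq:PTterm}
 \iota_*\Bigl(\theta\prod_i\sS(\beta_i;a_i)\Bigr),\qquad
 \theta\in\sR^*(\tB),\quad L=\sum_i\mu_i\beta_i,\quad\mu_i\geq1,
\end{equation}
where each $\beta_i$ is nonzero and effective on some fiber. For $\chi=-L^2/2$, one
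of these coefficients is a nonzero multiple of $\sS(L;a)$ plus
classes~\eqref{eq:PTterm} with $\sum\mu_i\geq2$.
\end{proposition}
\begin{proof}
On a fixed locus of Proposition~\ref{prop:fixed}, let $h_i$ be the hyperplane class
of $\PP(K_i)$. If $\beta_i=0$, the determinant of the universal map trivializes
$\cO(1)$, so $h_i=0$. The class $h$ pulls back to $\sum\mu_ih_i$.

In $K$-theory, $N^{\vir}$ is a finite combination of the complexes
$\RHom_\pi(\cE_i,\cE_j)$ with nonzero weights. Hence the coefficients of
$1/e(N^{\vir})$ are polynomials in the $h_i$ and in Chern classes of complexes
$\RHom_\pi(J_i,J_j(\beta))$.

Push forward along $\PP(K_i)$ by~\eqref{eq:segre} when $\beta_i=0$. When
$\beta_i\neq0$, use Lemma~\ref{lem:compare}. The result is a polynomial of the same
type, capped with the class of the fiber product over $\tB$ of $\mathbf H$ and the
spaces $\Div_{\beta_i}$ with their reduced classes. Lemma~\ref{lem:EGL} integrates
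over $\mathbf H$ and gives~\eqref{eq:PTterm}.

The nonzero class $\beta_{r-1}$ has coefficient $\mu_{r-1}=\sum m_i$. So the sum of
the coefficients in~\eqref{eq:PTterm} is at least $2$ unless $r=1$ and $m_0=1$. In
that case $\chi=-L^2/2$ forces $n_0=0$. The fixed locus is then $\Div_L$, with its
reduced class. The leading term of $1/e(N^{\vir})$ is a nonzero constant times a
power of $t$. Take the coefficient of that power.
\end{proof}

%=====================================================================
\section{The tautological assembly}\label{sec:assembly}

For $\beta\neq0$, let $E^r_\beta\subset B$ be the set of fibers on which $\beta$ is
a sum of at least $r$ nonzero effective classes. It is constructible and stable
under specialization, hence closed. It is empty for large $r$, since $\Div_\beta$
is of finite type. Every class pushed forward from $\Div_\beta$ is supported on
$E^1_\beta$.

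\begin{lemma}[Elimination]\label{lem:elim}
For each pair $(B,\beta)$ in some collection, let
$\mathcal A(B,\beta)\subset A^*(B)$ be a subspace of classes supported on
$E^1_\beta$. Suppose that every element of $\mathcal A(B,\beta)$ is the sum of a
tautological class supported on $E^1_\beta$ and finitely many classes
\[
 \iota_*(\theta\,x_1\cdots x_k),\qquad\theta\in\sR^*(\tB),\quad
 x_i\in\mathcal A(\tB,\beta_i),
\]
where the $(\tB,\beta_i)$ belong to the collection and $\beta=\sum\mu_i\beta_i$,
with $\mu_i\geq1$ and $\sum\mu_i\geq2$. Then $\mathcal A(B,\beta)\subset\sR^*(B)$
for every pair.
\end{lemma}
\begin{proof}
We show by induction on $r$, for all pairs at once, that each
$x\in\mathcal A(B,\beta)$ can be written as $x'+x''$. Here $x'$ is tautological and
supported on $E^1_\beta$, while $x''$ is supported on $E^r_\beta$. For $r=1$ take
$x'=0$.

For the inductive step, substitute $x_i=x_i'+x_i''$ and expand. The term
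$\iota_*(\theta x_1'\cdots x_k')$ is tautological and supported on $E^1_\beta$. In
every other term, all the $\beta_i$ are effective on the support, and one of them is
a sum of at least $r$ effective classes. Since $\sum\mu_i\geq2$, such a term is
supported on $E^{r+1}_\beta$. This completes the induction. For large $r$ we get
$x''=0$.
\end{proof}

\begin{lemma}[Structure of the maps classes]\label{lem:GW}
The coefficient of $t^{g-1-j}$ in $p_*(h^a\cap\GW_{1-g})$ is $(-1)^j\sG(L;g,j,a)$
plus a finite linear combination of classes
\[
 \iota_*\Bigl(\lambda^e\prod_{i=1}^k\sG(\beta_i;g_i,j_i,a_i)\Bigr),\qquad
 k\geq2,\quad L=\sum_i\beta_i,
\]
with each $\beta_i$ nonzero and effective on some fiber. Every other coefficient of
any $p_*(h^a\cap\GW_\chi)$ is a linear combination of these last classes alone.
\end{lemma}
\begin{proof}
Fixed stable maps land in $\cX^+\times\{0\}$. Up to a finite permutation group,
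their space is a fiber product over $B^+$ of spaces of connected maps. It is
quasi-smooth over the corresponding fiber power of the Picard space. By
Lemma~\ref{lem:pic}, its virtual class is $(-\lambda)^e$ times the product of the
reduced classes over $\tB$. A connected component of genus $g$ contributes the
factor $\sum_j(-1)^jc_j(\EE)t^{g-1-j}$ to $1/e(N^{\vir})$. The class $h$ is additive
over the components. For $k=1$ we have $\tB=B$ and $e=0$.
\end{proof}

\begin{theorem}\label{thm:main}
For every $B$, every nonzero $L\in\Lambda$, and all $g,j,a\geq0$, the class
$\sG(L;g,j,a)$ is tautological. Consequently
\[
 \epsilon_*\bigl(c_j(\EE)\cap[\Mbar_{g,n}(\pi,L)]^{\red}\bigr)\in\sR^{n+j-g}(\cX^n)
 \qquad\text{for all }n\geq0 .
\]
\end{theorem}
\begin{proof}
We use Theorem~\ref{thm:corr} once in each direction.

\step{1. Exceptional linear systems.}
Let $L$ be exceptional. Since $H$ is nef, all classes $\beta_i$ occurring in
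Lemma~\ref{lem:GW} and Proposition~\ref{prop:PT} are exceptional. By
Lemmas~\ref{lem:direct} and~\ref{lem:GW}, all coefficients of
$p_*(h^a\cap\GW_\chi)$ are tautological. By Theorem~\ref{thm:corr}, so are all
coefficients of $p_*(h^a\cap\PT_\chi)$. They are supported on $E^1_L$.

The last assertion of Proposition~\ref{prop:PT} now verifies the hypothesis of
Lemma~\ref{lem:elim}, for the collection of exceptional classes and the spans of the
$\sS(\beta;a)$. Together with Lemma~\ref{lem:direct}, this shows that $\sS(\beta;a)$
is tautological for every $\beta\neq0$ and on every $B$.

\step{2. Connected stable maps.}
Let $L\neq0$ be arbitrary. By Step~1 and Proposition~\ref{prop:PT}, all coefficients
of $p_*(h^a\cap\PT_\chi)$ are tautological. By Theorem~\ref{thm:corr}, so are those
of $p_*(h^a\cap\GW_\chi)$, and they are supported on $E^1_L$. Lemma~\ref{lem:GW}
verifies the hypothesis of Lemma~\ref{lem:elim}, for all nonzero classes and the
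spans of the $\sG(\beta;g,j,a)$. This proves the first assertion. The second follows
from Proposition~\ref{prop:eval} and~\eqref{eq:ell}.
\end{proof}

%=====================================================================
\section{Independent consistency checks}\label{sec:checks}

Neither of the following comparisons is used in the proofs.

\step{A smooth rational curve.}
Let $L$ be a root, and restrict to the open set of $B$ where it is represented by an
irreducible curve. There $\Div_L=B$. For $\chi\geq1$, the space $M^{\PT}_\chi$ is the
product of $\C$ with a $\PP^{\chi-1}$-bundle. Its obstruction bundle is a twist of
the relative cotangent bundle of the latter. The twist disappears on push-forward,
so
\[
 \sum_\chi\PT_\chi q^\chi=\frac1t\sum_{\chi\geq1}(-1)^{\chi-1}\chi\,q^\chi\,[B]
 =\frac{q}{t(1+q)^2}\,[B].
\]
On the side of stable maps, only the top Hodge class contributes, for dimension
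reasons. The local curve calculation of~\cite{FP} gives
$t^{-1}(2\sin(u/2))^{-2}[B]$. The two series agree under $-q=e^{iu}$.

\step{Genus one.}
For $g=1$, $n=2$ and $j=0$, Theorem~A reads
\[
 \epsilon_*[\Mbar_{1,2}(\pi,L)]^{\red}
 =N_1(L)(\ell_{(1)}+\ell_{(2)})+\sG(L;1,0,2),
\]
where the last term is a tautological divisor on $B$. This has the form found
directly in \cite[Section~3]{PY}.

%=====================================================================
\appendix
\section{Integrals over relative Hilbert schemes}\label{app:EGL}

The following is the recursion of~\cite{EGL}, carried out over a base as
in~\cite{MOP}.

\begin{lemma}\label{lem:EGL}
Let $\mathbf H$ be a fiber product over $B$ of relative Hilbert schemes of points of
$\pi$, with universal ideals $J_i$. The push-forward to $B$ of any polynomial in the
Chern classes of the complexes $\RHom_\pi(J_i,J_j(\beta))$, $\beta\in\Lambda$, lies
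in $\sR^*(B)$.
\end{lemma}
\begin{proof}
Call a class on $\mathbf H\times_B\cX^m$ \emph{standard} if it is a polynomial in
$\lambda$, the diagonals of $\cX^m$, and the pullbacks of $\ell_\beta$, $c_2$ and
$\ch_k(J_i)$ from the $m$ factors. By Grothendieck--Riemann--Roch, the given
polynomial is the push-forward of a standard class for some $m$. We show that every
standard class pushes forward to $\sR^*(B)$, by induction on the total length.

Suppose that one factor is $\Hilb^{n+1}$. The incidence space $\Hilb^{n,n+1}$ is
smooth over $B$ and generically finite of degree $n+1$ over $\Hilb^{n+1}$. It is also
the space of rank one quotients of the universal ideal $J^{(n)}$ on
$\Hilb^n\times_B\cX$, and it has the expected dimension~\cite{EGL}. On its product
with $\cX$ there is an exact sequence
\[
 0\longrightarrow J^{(n+1)}\longrightarrow J^{(n)}\longrightarrow
 \cO_\Delta\otimes\cO(1)\longrightarrow0 .
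\]
So a standard class pulls back to a polynomial in $c_1(\cO(1))$ whose coefficients
are standard classes for $\Hilb^n$, with one more factor $\cX$. The ideal $J^{(n)}$
has projective dimension at most one. By~\eqref{eq:segre} applied to its derived
dual, the powers of $c_1(\cO(1))$ push forward to polynomials in the
$\ch_k(J^{(n)})$. This lowers the total length by one.

When all lengths are zero, we are left with monomials on $\cX^m$ in diagonals,
$\lambda$, and the classes $\ell_\beta$ and $c_2$. Use $\Delta^2=\Delta\,c_2$ to
remove repeated diagonals. Each monomial then pushes forward to a product of powers
of $\lambda$ and classes $\pi_*(\ell_{\beta_1}\cdots\ell_{\beta_k}c_2^b)$, all of
which are tautological.
\end{proof}

%=====================================================================
\begin{thebibliography}{99}\small

\bibitem{AKLPR} D.~Aranha, A.~A.~Khan, A.~Latyntsev, H.~Park and C.~Ravi,
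\emph{Virtual localization revisited}, arXiv:2207.01652.

\bibitem{BSS} Y.~Bae and J.~Schmitt, \emph{Chow rings of stacks of prestable
curves I}, with an appendix joint with J.~Skowera, Forum Math. Sigma \textbf{10}
(2022).

\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone},
Invent. Math. \textbf{128} (1997), 45--88.

\bibitem{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev and N.~Shepherd-Barron,
\emph{Families of K3 surfaces}, J. Algebraic Geom. \textbf{7} (1998), 183--193.

\bibitem{Buelles} T.-H.~Buelles, \emph{Gromov--Witten classes of K3 surfaces},
arXiv:1912.00389.

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism
class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001),
81--100.

\bibitem{FP} C.~Faber and R.~Pandharipande, \emph{Hodge integrals and
Gromov--Witten theory}, Invent. Math. \textbf{139} (2000), 173--199.

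\bibitem{GT} A.~Gholampour and R.~P.~Thomas, \emph{Degeneracy loci, virtual cycles
and nested Hilbert schemes II}, arXiv:1902.04128.

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual
classes}, Invent. Math. \textbf{135} (1999), 487--518.

\bibitem{Khan} A.~A.~Khan, \emph{Virtual fundamental classes of derived stacks I},
arXiv:1909.01332.

\bibitem{Kresch1} A.~Kresch, \emph{Canonical rational equivalence of intersections
of divisors}, Invent. Math. \textbf{136} (1999), 483--496.

\bibitem{Kresch2} A.~Kresch, \emph{Cycle groups for Artin stacks}, Invent. Math.
\textbf{138} (1999), 495--536.

\bibitem{MOP} A.~Marian, D.~Oprea and R.~Pandharipande, \emph{Segre classes and
Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017),
239--267.

\bibitem{MNOP} D.~Maulik, N.~Nekrasov, A.~Okounkov and R.~Pandharipande,
\emph{Gromov--Witten theory and Donaldson--Thomas theory I, II}, Compos. Math.
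\textbf{142} (2006), 1263--1304.

\bibitem{MP} D.~Maulik and R.~Pandharipande, \emph{Gromov--Witten theory and
Noether--Lefschetz theory}, arXiv:0705.1653.

\bibitem{MPT} D.~Maulik, R.~Pandharipande and R.~P.~Thomas, \emph{Curves on K3
surfaces and modular forms}, arXiv:1001.2719.

\bibitem{Oberdieck} G.~Oberdieck, \emph{Marked relative invariants and GW/PT
correspondences}, arXiv:2112.11949.

\bibitem{OP} G.~Oberdieck and R.~Pandharipande, \emph{The multiple cover formula
for K3 and abelian surfaces}, arXiv:2605.30008.

\bibitem{PTBPS} R.~Pandharipande and R.~P.~Thomas, \emph{Stable pairs and BPS
invariants}, J. Amer. Math. Soc. \textbf{23} (2010), 267--297.

\bibitem{PTKKV} R.~Pandharipande and R.~P.~Thomas, \emph{The Katz--Klemm--Vafa
conjecture for K3 surfaces}, arXiv:1404.6698.

\bibitem{PY} R.~Pandharipande and Q.~Yin, \emph{Relations in the tautological ring
of the moduli space of K3 surfaces}, J. Eur. Math. Soc. \textbf{22} (2020),
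213--252; arXiv:1607.08758.

\bibitem{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi--Yau
threefolds}, arXiv:2308.02948.

\bibitem{STV} T.~Sch\"urg, B.~To\"en and G.~Vezzosi, \emph{Derived algebraic
geometry, determinants of perfect complexes, and applications to obstruction
theories for maps and complexes}, arXiv:1102.1150.

\bibitem{Vistoli} A.~Vistoli, \emph{Intersection theory on algebraic stacks and on
their moduli spaces}, Invent. Math. \textbf{97} (1989), 613--670.

\bibitem{Weibel} C.~Weibel, \emph{Homotopy algebraic $K$-theory}, Contemp. Math.
\textbf{83} (1989), 461--488.

\end{thebibliography}
\end{document}
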